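# Subconvexity for triple product L-functions in the QUE-like case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a subconvex bound for $L(1/2,\pi_1\times\pi_2\times\pi_3)$ over a number field, in the level, weight and spectral aspects at once. We assume that all three representations vary, and that at each place one of them is unramified or bounded. Conductor dropping is unrestricted. In particular the bound applies to triples that are QUE-like at every place, where the theorem of Hu, Michel and Nelson gives only convexity. The proof replaces equidistribution of mass by a positivity property of Hecke correlations.

## 1. Introduction

Let $F$ be a number field, and let $\pi_1,\pi_2,\pi_3$ be unitary cuspidal automorphic representations of $\mathrm{GL}_2$ over $F$ whose central characters have trivial product. Write $Q=\prod_vQ_v$ for the analytic conductor of $L(s,\pi_1\times\pi_2\times\pi_3)$. The convexity bound for the central value is $Q^{1/4+\varepsilon}$, and the subconvexity problem asks for an exponent below $1/4$.

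With two of the representations fixed, power savings go back to Bernstein and Reznikov [BR] and to Venkatesh [V]; see also [MV, BJN]. Hu, Michel and Nelson [HMN] let all three vary. For trivial central characters, bounded archimedean components, and coprime conductors of $\pi_2$ and $\pi_3$, they prove

$$L(\tfrac12,\pi_1\times\pi_2\times\pi_3)\ll Q^{1/4+\varepsilon}P^{-\delta},\qquad P=\prod_v\frac{Q_v^{1/2}}{\max_{i=2,3}C_v(\pi_i\times\tilde\pi_i)}.\tag{1.1}$$

A place contributes nothing to $P$ if one local component is unramified and the other two are contragredient. They call this situation *QUE-like*. For recent work on the Rankin–Selberg case see [HY, W]. For general triples that are QUE-like at every place, the only published improvement on convexity that we know of is by a power of $\log Q$ [ST].

We show that QUE-like behaviour is no obstruction once all three representations vary.

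**Theorem 1.1.** *Suppose that at each finite place at least one $\pi_{i,v}$ is unramified, and that at each archimedean place at least one $\pi_{i,v}$ has analytic conductor at most $M$. Then, for some $\delta=\delta(F)>0$,*

$$L(\tfrac12,\pi_1\times\pi_2\times\pi_3)\ll_{F,M,\varepsilon}Q^{1/4+\varepsilon}\Big(\min_iC(\pi_i\times\tilde\pi_i)\Big)^{-\delta}.$$

This falls short of a complete solution of the subconvexity problem in two respects. Places at which all three representations are ramified or large are excluded. Also, nothing is saved when $\pi_3$ is fixed and $\pi_2=\tilde\pi_1$. That case is quantum unique ergodicity with a power rate; logarithmic rates were recently obtained in [Hua, Z].

### 1.1. The QUE-like range

The contragredient pair may change from one place to another. A triple can therefore be QUE-like everywhere although no two of its members are close globally.

**Example 1.2.** In each case below, $Q_v\asymp\max_iC_v(\pi_i\times\tilde\pi_i)^2$ for all $v$.

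1. Take newforms over $\mathbb Q$ of bounded weight and of levels $p_2p_3$, $p_1p_3$, $p_1p_2$, for primes $p_1<p_2<p_3$, with any nebentypus characters of trivial product. Then $Q\asymp(p_1p_2p_3)^4$, and we save a power of $p_2$.
2. Take a Maass newform of level $p$ and spectral parameter $T$, a Maass form of level one and parameter $T+O(1)$, and a newform of weight $2$ and level $p$. Then $Q\asymp(Tp)^4$, and we save a power of $\min(T,p)$.
3. Over a totally real cubic field, take Hilbert eigenforms of level one and weights $(2,k,k)$, $(k,2,k)$, $(k,k,2)$. The convexity bound $k^{3+\varepsilon}$ improves to $k^{3-\delta}$.

### 1.2. Main result and strategy of proof

Call $\pi_{i,v}$ *small* if some twist of it is unramified ($v$ finite) or has conductor at most $M$ ($v$ archimedean).

**Theorem 1.3.** *Let $S_1,S_2,S_3$ be a partition of the places of $F$ such that $\pi_{i,v}$ is small for all $v\in S_i$. Put $Q_{S_i}=\prod_{v\in S_i}Q_v$. Then, for some $\delta=\delta(F)>0$,*

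$$L(\tfrac12,\pi_1\times\pi_2\times\pi_3)\ll_{F,M,\varepsilon}Q^{1/4+\varepsilon}\Big(\frac{Q}{\max_iQ_{S_i}}\Big)^{-\delta}.$$

In the setting of (1.1), Theorem 1.1 allows $P$ to be replaced by $P\min_iC(\pi_i\times\tilde\pi_i)$. So in that setting subconvexity can fail only if the triple is essentially QUE-like and one of its members is essentially fixed up to twist.

As in [V, MV, HMN], we write the central value as a period, amplify $\pi_1$ following [DFI], and remove $\pi_1$ by the Cauchy–Schwarz inequality. This leaves integrals $\int a_2a_3$, where $a_i$ is the pointwise correlation of a form in $\pi_i$ with a Hecke translate of itself. The papers just cited show that one $a_i$ is close to its mean value. In the QUE-like case that statement is itself a form of QUE with a power rate.

Much less suffices when both $\pi_2$ and $\pi_3$ are large. For translates of degree $m$, amplification needs $\int a_2a_3\ll m^{-1/2-\delta}$ on average. It is therefore enough that $\|a_2\|_2\ll m^{-1/4-\delta}$ and $\|a_3\|_2\ll m^{-1/4+\varepsilon}$ on average, although the mean values are expected to be as small as $m^{-1/2}$.

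### 1.3. Main global ingredient

The nonnegative number $m^{1/2}\|a_i\|_2^2$ equals, up to an error, the average of the Hecke eigenvalue $\lambda_\tau(m)$ over an auxiliary family of representations $\tau$. By positivity, we may replace the irregular coefficients of the amplifier by a smooth weight. For a long amplifier, the functional equations of the $\tau$ then give cancellation.

If $\pi_1$ has small eigenvalues at primes, the amplifier is supported on squares and this argument fails. We then use a zero density theorem, and apply positivity a second time to bound the weight of each exceptional $\tau$.

### 1.4. The structure of the paper

Section 2 fixes notation. Section 3 deduces the theorems from Proposition 3.1, on local test vectors, and Proposition 3.3, on Hecke correlations. Section 4 treats local Rankin–Selberg integrals. Proposition 3.3 is proved in Section 5, and Proposition 3.1 in Section 6.

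## 2. Notations

### 2.1. Representations

At a finite place we use the usual notation $\mathfrak o,\mathfrak p,\varpi,q$. We put $K_v=\mathrm{GL}_2(\mathfrak o)$ and write $K_v(n)$ for its principal congruence subgroups. At an archimedean place, $e=[F_v:\mathbb R]$. Let $a(y)=\mathrm{diag}(y,1)$, and let $n(x)$, $n^-(x)$ be the upper and lower unipotent matrices.

Below, $G$ is the multiplicative group of a quaternion algebra split at all finite places, and $G^1$ is its norm one subgroup. We give $X=\mathbb A^\times G(F)\backslash G(\mathbb A)$ its probability measure.

A vector $\varphi$ in a unitary representation of $G_v$ has *level $d$* if:

- for $v$ finite, $d=q^n$ and $K_v(n)$ fixes $\varphi$;
- for $v$ archimedean, $\|\mathcal D\varphi\|\ll_{\mathcal D}d^{j/e}$ for every $\mathcal D$ of degree $j\ge0$ in the enveloping algebra of $G_v^1$.

Generic unitary representations are normed in the Kirillov model. All that occur are $\theta$-tempered with $\theta=7/64$ [BB]. At an archimedean place, a Whittaker function of level $d$ and bounded central character satisfies [MV, Proposition 3.2.3]

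$$W(a(y))\ll d^{O(1)}|y|_v^{1/2-\theta-\varepsilon}(1+|y|_v)^{-2}.\tag{2.1}$$

### 2.2. L-functions

We quote the following results.

**(L1)** Let $\Pi$ be an isobaric sum of unitary cuspidal representations, of total degree at most $4$. Then $L(s,\Pi)$ satisfies the convexity bound, and $\sum_{N\mathfrak n\le Y}|\lambda_\Pi(\mathfrak n)|^2\ll Y(YC(\Pi))^\varepsilon$, the sum being over $\mathfrak n$ prime to the conductor [Li]. Taking $\Pi=1\boxplus\mathrm{Ad}\,\tau$ [GJ] gives the same bound for $\sum\lambda_\tau(\mathfrak n)^4$, for $\tau$ cuspidal on $\mathrm{PGL}_2$.

**(L2)** One has $L(1,\mathrm{Ad}\,\pi)=C(\pi\times\tilde\pi)^{o(1)}$ and $L(1,\chi)^{-1}\ll C(\chi)^\varepsilon$ for unitary Hecke characters $\chi$ ([HL, Li] and Siegel's theorem). The constants are ineffective.

**(L3)** There is $\delta_0>0$ with $L(1/2,\chi)\ll C(\chi)^{1/4-\delta_0}$ for all unitary Hecke characters $\chi$ [MV].

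**(L4)** For $n\le3$, the number of unitary cuspidal $\Pi$ on $\mathrm{GL}_n$, with central character of finite order and $C(\Pi)\le C$, such that $L(s,\Pi)$ has a zero in $\Re s\ge1-\alpha$, $|\Im s|\le T$, is $\ll(CT)^{O_F(\alpha)+\varepsilon}$ [TZ].

**(L5)** The lift $\mathrm{Ad}\,\tau$ determines $\tau$ up to twist [R].

### 2.3. Convention for inequalities

Implied constants may depend on $F,M,\varepsilon$, and $\varepsilon$ may change from line to line. We write $A\lesssim B$ for $A\ll Q^\varepsilon B$. A quantity is *negligible* if it is $O_A(Q^{-A})$ for every $A$.

Let $S$ consist of the archimedean places, the places ramified over $\mathbb Q$, and those with $Q_v>1$. A product of bounded constants over $S$ is $\lesssim1$. Ideals are prime to $S$ unless we say otherwise.

## 3. Bounds for global periods

### 3.1. The triple product formula

We may assume that the central value is nonzero. By [HK, P], there is a quaternion algebra on which the global trilinear period does not vanish. It splits wherever some $\pi_{i,v}$ is a principal series, and so at every finite place. We view the $\pi_i$ as representations of $G$.

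Ichino's formula [I] says that

$$\int_X\varphi_1\varphi_2\varphi_3=\mathcal L\prod_v\mathcal T_v(\varphi_{1,v},\varphi_{2,v},\varphi_{3,v}),\qquad|\mathcal L|^2\asymp\frac{L(1/2,\pi_1\times\pi_2\times\pi_3)}{\prod_iL(1,\mathrm{Ad}\,\pi_i)}.\tag{3.1}$$

Here $\mathcal T_v\neq0$ is an invariant trilinear form with

$$|\mathcal T_v(\varphi_1,\varphi_2,\varphi_3)|^2=c_v\int_{F_v^\times\backslash G_v}\prod_i\langle g\varphi_i,\varphi_i\rangle\,dg.$$

The factor $c_v\asymp1$ is normalized so that $\mathcal T_v=1$ on unramified data.

### 3.2. Test vectors

Our test vectors are random, and $\mathbb E$ denotes expectation. This is a way of writing the positive Hermitian forms used in [BR].

We freely twist $\pi_{1,v},\pi_{2,v},\pi_{3,v}$ by unitary characters with trivial product. This multiplies the group action by scalars of modulus one. It affects neither $\mathcal T_v$ nor the action on products $\varphi\overline{\varphi'}$ with $\varphi,\varphi'\in\pi_i$. We always arrange that the archimedean central characters are bounded.

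For finite $v$, put $J_v=K_v(1)$ if $Q_v>1$ and $q\le q_0$, where $q_0$ is a large constant exceeding the norm of every prime above $2$. Otherwise put $J_v=K_v$.

**Proposition 3.1.** *Let $v\in S_3$ and $\varepsilon>0$. After twisting, there are numbers $1\le D_v\le d_v$ with $Q_v^{1/4}\ll d_v\ll Q_v^{1/4+\varepsilon}$, a unit vector $\varphi_{3,v}$, and a random pair of unit vectors $(\varphi_{1,v},\varphi_{2,v})$ with the following properties.*

0. *The vectors $\varphi_{1,v},\varphi_{2,v}$ have level $d_v$. The vector $\varphi_{3,v}$ is fixed by $J_v$ if $v$ is finite, and has level $1$ otherwise.*
1. *$|\mathbb E\,\mathcal T_v(\varphi_{1,v},\varphi_{2,v},\varphi_{3,v})|^2\gg Q_v^{-\varepsilon}D_v^{-1}$.*
2. *$\mathbb E|\langle\varphi_{i,v},\xi\rangle|^2\ll D_v^{-1}\|\xi\|^2$ for $i=1,2$ and all $\xi\in\pi_{i,v}$.*
3. *The pair is the translate of another random pair by an independent random element $g$. The law of $g$ is Haar measure on $J_v$ if $v$ is finite, and a fixed smooth compactly supported density on $G^1_v$ otherwise.*

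*If $v$ is finite and $Q_v=1$, then $d_v=1$ and the vectors are spherical. If $v$ is finite and $Q_v>1$, then $d_v\ge q$. The same holds for $S_1$ and $S_2$, with the indices permuted.*

Make these choices independently at all places. Let $\alpha_i$ denote the randomness at the places of $S_i$, and put $d_i=\prod_{v\in S_i}d_v$ and $D_i=\prod_{v\in S_i}D_v$. We obtain unit vectors

$$\varphi_1(\alpha_2,\alpha_3),\qquad\varphi_2(\alpha_1,\alpha_3),\qquad\varphi_3(\alpha_1,\alpha_2).$$

Property (0) gives $C_v(\pi_i\times\tilde\pi_i)\ll d_v^8$ for $v\notin S_i$. Hence $C(\pi_i\times\tilde\pi_i)\lesssim(Q/Q_{S_i})^2$, and Theorem 1.1 follows from Theorem 1.3.

Renumber so that $d_1\le d_3\le d_2$, and put $\mathcal G=\mathbb E_{\alpha_1}\varphi_2\varphi_3$. By (3.1), (L2) and property (1),

$$L(\tfrac12,\pi_1\times\pi_2\times\pi_3)\lesssim D_1D_2D_3\Big|\mathbb E\int_X\varphi_1\mathcal G\Big|^2.\tag{3.2}$$

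### 3.3. Hecke correlations

Let $T_{\mathfrak m}$ be $N\mathfrak m^{-1/2}$ times the integral of the translations by integral matrices outside $S$ whose determinant generates $\mathfrak m$. With $\alpha_3'$ an independent copy of $\alpha_3$, define

$$\rho_2=\mathbb E_{\alpha_1}\big[\varphi_2(\alpha_1,\alpha_3)\overline{\varphi_2(\alpha_1,\alpha_3')}\big],\qquad w_2(\mathfrak m)=\mathbb E\langle T_{\mathfrak m}\rho_2,\rho_2\rangle,\qquad\kappa_2=\frac{d_1d_3}{D_1D_3}.$$

Define $\rho_3,w_3,\kappa_3$ by interchanging the indices $2$ and $3$.

**Lemma 3.2.** *We have $w_i(\mathfrak m)\ge0$ and $|\mathbb E\langle T_{\mathfrak m}\mathcal G,\mathcal G\rangle|^2\le w_2(\mathfrak m)w_3(\mathfrak m)$.*

*Proof.* For a matrix $u$ occurring in $T_{\mathfrak m}$, put

$$a_2(x)=\mathbb E_{\alpha_3}\big[\varphi_2(\alpha_1,\alpha_3)(xu)\,\overline{\varphi_2(\alpha_1',\alpha_3)(x)}\big],$$

and define $a_3$ likewise. Since $\alpha_2$ and $\alpha_3$ are independent,

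$$\mathbb E\int_X\mathcal G(xu)\overline{\mathcal G(x)}\,dx=\mathbb E_{\alpha_1,\alpha_1'}\int_Xa_2a_3.$$

Expanding the square and interchanging the expectations gives

$$\mathbb E_{\alpha_1,\alpha_1'}\int_X|a_i|^2=\mathbb E\int_X\rho_i(xu)\overline{\rho_i(x)}\,dx.$$

Now integrate over $u$ and apply Cauchy–Schwarz. ∎

**Proposition 3.3.** *Let $(w,\kappa,d)$ be $(w_2,\kappa_2,d_3)$ or $(w_3,\kappa_3,d_2)$. Put*

$$\Sigma_1(Y)=\sum_{N\mathfrak a,N\mathfrak b\le Y}\ \sum_{\mathfrak c\mid(\mathfrak a,\mathfrak b)}w(\mathfrak a\mathfrak b\mathfrak c^{-2}),\qquad\Sigma_2(Y)=\sum_{N\mathfrak n\le Y}w(\mathfrak n^2).$$

*For $1\le Y\le d$ we have $\Sigma_1(Y)\lesssim\kappa Y^2$ and $\Sigma_2(Y)\lesssim\kappa Y$. For $Y=d^{3/4}$, both bounds hold with an additional factor $d^{-\delta}$, where $\delta=\delta(F)>0$.*

### 3.4. The amplification method

*Proof of Theorem 1.3.* We claim that, for some $\delta'>0$,

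$$\Big|\mathbb E\int_X\varphi_1\mathcal G\Big|^2\lesssim(\kappa_2\kappa_3)^{1/2}d_3^{-\delta'}.\tag{3.3}$$

If $d_3\lesssim1$, this follows from $\mathbb E\|\mathcal G\|^2\le(w_2(1)w_3(1))^{1/2}$. Otherwise put $Z=d_3^{3/4}$. There are $\gg Z^{1/2}/\log Z$ primes $\mathfrak l\notin S$ with $N\mathfrak l\le Z^{1/2}$. Let $\lambda$ denote the Hecke eigenvalues of $\varphi_1$. For each $\mathfrak l$, one of $|\lambda(\mathfrak l)|$ and $|\lambda(\mathfrak l^2)|$ is at least $1/2$.

Let $\mathcal A$ be a finite set of ideals. Apply $\sum_{\mathfrak a\in\mathcal A}x_{\mathfrak a}T_{\mathfrak a}$ to $\varphi_1$, with $|x_{\mathfrak a}|=1$ and $x_{\mathfrak a}\lambda(\mathfrak a)\ge0$. Move this operator onto $\mathcal G$, and use Cauchy–Schwarz, the Hecke relations and Lemma 3.2. This gives

$$\Big(\sum_{\mathfrak a\in\mathcal A}|\lambda(\mathfrak a)|\Big)^2\Big|\mathbb E\int_X\varphi_1\mathcal G\Big|^2\le\sum_{\mathfrak a,\mathfrak b\in\mathcal A}\ \sum_{\mathfrak c\mid(\mathfrak a,\mathfrak b)}(w_2w_3)^{1/2}(\mathfrak a\mathfrak b\mathfrak c^{-2}).$$

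We bound the right side by Cauchy–Schwarz and Proposition 3.3. We use the saving for $w_2$, and for $w_3$ only that $Z\le d_2$.

Suppose that $|\lambda(\mathfrak l)|\ge1/2$ for at least half of the $\mathfrak l$. Let $\mathcal A$ consist of the products of two distinct such primes. The first factor on the left is then $\gtrsim Z^2$, and the right side is $\lesssim(\kappa_2\kappa_3)^{1/2}Z^2d_3^{-\delta/2}$.

Otherwise let $\mathcal A$ consist of the $\mathfrak l^2$. The first factor is then $\gtrsim Z$. On the right, the unit ideal occurs $O(Z^{1/2})$ times. Every other ideal that occurs is $\mathfrak n^2$ with $N\mathfrak n\le Z$, and occurs at most twice. So the right side is $\lesssim(\kappa_2\kappa_3)^{1/2}(Z^{1/2}+Zd_3^{-\delta/2})$. This proves (3.3).

Since $D_i\le d_i$, we have $D_1D_2D_3(\kappa_2\kappa_3)^{1/2}\le d_1d_2d_3\lesssim Q^{1/4}$. Also $Q/Q_{S_2}\lesssim d_3^8$. The theorem follows from (3.2) and (3.3). ∎

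## 4. Local preparations

### 4.1. Rankin–Selberg integrals

Let $\pi,\pi'$ be generic unitary representations of $\mathrm{GL}_2(F_v)$ with inverse central characters. Let $W,W'$ be Whittaker functions for them, with respect to opposite additive characters. For $x\in F_v^2\setminus\{0\}$, choose $g_x\in\mathrm{SL}_2(F_v)$ with bottom row $x$. For a unitary character $\chi$ and a Schwartz function $\Phi$, put

$$H(s,\chi;x)=\int_{F_v^\times}(WW')(a(y)g_x)\,\chi(y)|y|_v^{s-1}\,d^\times y,\qquad\Psi(s,\chi;\Phi)=\int\Phi(x)H(s,\chi;x)\,dx.$$

These converge for $\Re s>2\theta$. On $\Re s=1$, the function $|H|$ is invariant under scaling $x$ and is at most $\|W\|\|W'\|$.

Let $L(s)$, $\gamma(s)$ and $C_\chi$ be the $L$-factor, $\gamma$-factor and conductor of $\pi\times\pi'\otimes\chi$. By [J], $\Psi/L$ is entire, and it is a Laurent polynomial in $q^s$ if $v$ is finite. Away from its poles, $\Psi$ is bounded in vertical strips. With $\hat\Phi$ the symplectic Fourier transform,

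$$\Psi(1-s,\chi^{-1};\hat\Phi)=\pm\gamma(s)\Psi(s,\chi;\Phi).\tag{4.1}$$

**Lemma 4.1.** *Put $\mathcal N(\chi,\Phi)^2=\int|\Psi(1+it,\chi;\Phi)|^2e^{-t^2}dt$. For $\sigma\in\{1/4,1/2\}$,*

$$\Psi(\sigma,\chi;\Phi)\ll C_\chi^{(\sigma-1)/2}\,\mathcal N(\chi,\Phi)^\sigma\,\mathcal N(\chi^{-1},\hat\Phi)^{1-\sigma}.$$

*Proof.* For $v$ finite put $p(s)=1/L(s)$. For $v$ archimedean put $p(s)=\prod(s-s_j)/(s-s_j+2)$, over the poles $s_j$ of $L$ with $\Re s_j\ge-1/2$. Then $p\ll1$ on $\Re s=1$, and $|p(\sigma)|\gg1$ because $2\theta<1/4$. Moreover $p(it)/\gamma(it)\ll C_\chi^{-1/2}(1+|t|)^{O(1)}$, by Stirling's formula in the archimedean case.

The function $f(s)=e^{s^2}p(s)\Psi(s,\chi;\Phi)$ is holomorphic and bounded on $0\le\Re s\le1$. Subharmonicity of $\log|f|$ and Jensen's inequality give $f(\sigma)\ll\|f(1+i\,\cdot)\|_2^\sigma\|f(i\,\cdot)\|_2^{1-\sigma}$. Now apply (4.1). ∎

### 4.2. Integrals of the test vectors

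Let $\mathbb S$ be the set of primitive vectors in $\mathfrak o^2$, or the unit sphere if $v$ is archimedean, with its probability measure.

**Lemma 4.2.** *Let $W\in\pi$ be one of the two random vectors of Proposition 3.1. Let $\pi'=\tilde\pi$ and $C(\chi)\ll Q^{O(1)}$.*

*(a) If $W'=\overline W$, then $\mathbb EH(\sigma,\chi;x)\ll C_\chi^{(\sigma-1)/2}$ for $x\in\mathbb S$ and $\sigma\in\{1/4,1/2\}$.*

*(b) If $\overline{W'}$ is an independent copy of $W$, then*

$$\mathbb E\|H(\tfrac12,\chi;\cdot)\|^2_{L^2(\mathbb S)}\lesssim\min\Big(\frac{d_v}{D_v}C_\chi^{-1/2},\ D_v^{-1/3}C_1^{-1/2}\Big).$$

*At finite places, $\lesssim$ may be replaced by $\ll$.*

*Proof.* (a) By property (3), $\mathbb EH(\sigma,\chi;x)$ is an average of integrals $\Psi(\sigma,\chi;\Phi)$ of unit vectors, where $\Phi$ is the density of $xg$. At finite places we may take $g\in J_v\cap\mathrm{SL}_2$. Since $\|\Phi\|_1+\|\hat\Phi\|_1\ll1$, Lemma 4.1 gives the claim.

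(b) Multiplication by $\chi|\cdot|^{it}$ is unitary on the Kirillov model. So property (2) gives

$$\mathbb E|H(1+it,\chi^{\pm1};x)|^2\ll D_v^{-1}.\tag{4.2}$$

Cauchy–Schwarz, independence and part (a) give $\mathbb E|H(\frac14+it,\chi;x)|^2\ll C_1^{-3/4}$ for $x\in\mathbb S$. The three lines theorem now yields the second bound.

For the first bound, fix $W,W'$, and put

$$h=\|H(\tfrac12,\chi;\cdot)\|_{L^2(\mathbb S)},\qquad h_1^2=\sum_\pm\int\|H(1+it,\chi^{\pm1};\cdot)\|^2_{L^2(\mathbb S)}e^{-t^2}dt.$$

Let $\Phi$ be $\overline{H(\frac12,\chi;\cdot)}$ times the indicator of $\mathbb S$ if $v$ is finite, and times a fixed smooth nonnegative radial cutoff to an annulus otherwise. Then $\Psi(\frac12,\chi;\Phi)\asymp h^2$ and $\|\Phi\|_2\asymp h$.

If $v$ is finite, $\Phi$ is invariant under translation by $\mathfrak p^n\times\mathfrak p^n$, where $q^n=d_v$. So $\hat\Phi$ is supported in a ball of volume $O(d_v^2)$. If $v$ is archimedean, (2.1) shows that the $j$-th derivatives of $\Phi$ are $\ll Q^{O(1)}d_v^{j/e}$. So $\hat\Phi$ has negligible $L^1$-mass outside a ball of volume $\lesssim d_v^2$.

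By Plancherel's formula, $\mathcal N(\chi,\Phi)\ll hh_1$ and $\mathcal N(\chi^{-1},\hat\Phi)\lesssim d_vhh_1$, up to a negligible term. Lemma 4.1 gives $h^2\lesssim C_\chi^{-1/2}d_vh_1^2$, again up to a negligible term. Finally $\mathbb Eh_1^2\ll D_v^{-1}$ by (4.2). ∎

## 5. Cancellation in Hecke correlations

We prove Proposition 3.3. The argument does not use the ordering of the $d_i$. We may therefore take $(\pi,\rho,w,\kappa)=(\pi_2,\rho_2,w_2,\kappa_2)$ and $(d,D)=(d_3,D_3)$. Note that $d/D\le\kappa$.

### 5.1. The total mass

**Lemma 5.1.** *Let $\varphi=\otimes\varphi_v\in\pi$ be spherical outside $S$, with independent random components. Suppose that $\varphi_v$ has level $d_v'\ll Q^{O(1)}$ and satisfies property (2) with $D_v'$ in place of $D_v$, where $1\le D_v'\le d_v'$ and $\prod d_v'\ll Q^{O(1)}$. Then $h=\mathbb E|\varphi|^2$ satisfies $\int_Xh^2\lesssim\prod_vd_v'/D_v'$.*

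*Proof.* Let $U=\prod U_v$, where $U_v=K_v$ at finite places and $U_v$ is a fixed compact neighbourhood of $1$ at the others. Let $\mathrm{ht}$ be the usual height function on $X$, equal to $1$ if $X$ is compact. Reduction theory gives $\int_U|\xi(xu)|^2du\ll\mathrm{ht}(x)\|\xi\|^2$ for all $\xi\in\pi$.

For $v$ finite, let $A_v$ be the projection onto the vectors of level $d_v'$. Its rank is $O(d_v')$ [C]. For $v$ archimedean, put $R=(d_v')^{1/e}$ and $A_v=(1+\Delta/R^2)^{-2}$, where $\Delta\ge0$ is the Laplacian of $G_v^1$. The operator $A=\otimes A_v$ satisfies

$$\operatorname{tr}A\lesssim\prod d_v',\qquad uAu^{-1}\asymp A\quad(u\in U),\qquad\mathbb E|\langle\varphi,\xi\rangle|^2\lesssim\frac{\langle A\xi,\xi\rangle}{\prod D_v'}.$$

At archimedean places, the first statement follows by summing over types of the maximal compact subgroup. The second holds because $U_v$ distorts the rescaled Sobolev norm $\|(1+\Delta/R^2)\xi\|$ by a bounded factor. For the third, use property (2) on the subspace $\Delta\le Q^\varepsilon R^2$; the remaining part of $\varphi_v$ is negligible in every Sobolev norm.

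Let $\xi_j$ be an orthonormal eigenbasis of $A$, with eigenvalues $a_j$. Then

$$h(x)\prod D_v'\lesssim\sum_ja_j|\xi_j(x)|^2\ll\int_U\sum_ja_j|\xi_j(xu)|^2du\lesssim\mathrm{ht}(x)\prod d_v'.$$

It remains to show that $\int h\cdot\mathrm{ht}\lesssim1$ when $G=\mathrm{GL}_2$. Majorize $\mathrm{ht}$ by the spherical Eisenstein series at $s=1+\varepsilon$, and unfold. The global factor is $\lesssim1$ by (L1) and (L2). The local factor at $v\in S$ is an average of $\int|W_v(a(y)g_x)|^2|y|_v^\varepsilon d^\times y$ over $x\in\mathbb S$, and this is $O((d_v')^\varepsilon)$ by the level condition. ∎

Cauchy–Schwarz in $\alpha_1$ gives $\mathbb E|\rho|^2\le(\mathbb E|\varphi_2|^2)^2$. Therefore

$$\mathbb E\|\rho\|^2\lesssim\kappa.\tag{5.1}$$

### 5.2. The spectral expansion

Put $y_v=d_v$ for $v\in S_3$, and $y_v=1$ otherwise. At finite $v\in S_3$, the function $\rho$ has level $d_v$. At the other finite places it is fixed by $J_v$, by property (3) on $S_1$ and by property (0) on $S_2$.

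At an archimedean place, derivatives of $\rho$ of order $j$ have norm $\ll_jQ^{O(1)}y_v^{j/e}$, where the exponent $O(1)$ is independent of $j$. For $v\in S_1$, put the derivatives on the density in property (3). For the other $v$, use the Leibniz rule. In both cases, Lemma 5.1 with $D_v'=1$ bounds the $L^4$-norms that arise.

Thus, apart from a negligible part, $\rho$ is made up of one-dimensional representations and of representations $\tau$ of $\mathrm{PGL}_2$, unramified outside $S$, with

$$C(\tau)\lesssim d^2.$$

A quadratic character $\eta$ of the reduced norm contributes only if $\pi\simeq\pi\otimes\eta$, and there are at most four such $\eta$. By property (2), each has mass $\mathbb E|\langle\rho,\eta\rangle|^2\lesssim1/D\le\kappa/d$.

For cuspidal $\tau$ as above, let $\mu(\tau)$ be the expected squared norm of the projection of $\rho$ to $\tau$. Define $\mu_{\rm Eis}$ likewise for the continuous spectrum. Then $\sum\mu(\tau)+\mu_{\rm Eis}\lesssim\kappa$ by (5.1), and

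$$w(\mathfrak m)=\sum_\tau\mu(\tau)\lambda_\tau(\mathfrak m)+O\Big((QN\mathfrak m)^\varepsilon\Big(\mu_{\rm Eis}+\frac{\kappa N\mathfrak m^{1/2}}d\Big)\Big).\tag{5.2}$$

The Hecke relation

$$\lambda_\tau(\mathfrak a)^2=\sum_{\mathfrak n\mid\mathfrak a}\lambda_\tau(\mathfrak n^2)\tag{5.3}$$

and (L1) give $\sum_{N\mathfrak n\le Y}|\lambda_\tau(\mathfrak n^2)|\lesssim Y^{1+\varepsilon}$. Together with (L1) and (5.2), this proves the first assertion of Proposition 3.3.

### 5.3. The continuous spectrum

**Lemma 5.2.** *For some $\delta_1>0$ we have $\mu_{\rm Eis}\lesssim\kappa d^{-\delta_1}$.*

*Proof.* We may assume $G=\mathrm{GL}_2$. Unfolding and (L2) give, up to a negligible term,

$$\mu_{\rm Eis}\lesssim\int|L(\tfrac12,\chi)|^2\,|L(\tfrac12,\mathrm{Ad}\,\pi\otimes\chi)|^2\prod_{v\in S}Z_v(\chi)\,d\chi.$$

The integral is over unitary Hecke characters unramified outside $S$, with $C_v(\chi)\ll y_v$ at finite places and $C_v(\chi)\lesssim y_v$ at archimedean places.

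The factor $Z_v$ equals $\|\mathbb EH\|^2_{L^2(\mathbb S)}$ on $S_1$, as in Lemma 4.2(a). It equals $\mathbb E\|H\|^2_{L^2(\mathbb S)}$ on $S_3$, as in Lemma 4.2(b). On $S_2$ it is $O(1)$, and $\prod_{v\in S_2}C_v(\pi\times\tilde\pi\otimes\chi)\lesssim1$. Hence

$$\prod Z_v(\chi)\lesssim\kappa\min\big(C(\pi\times\tilde\pi\otimes\chi)^{-1/2},\ d^{-1/3}C(\pi\times\tilde\pi)^{-1/2}\big).\tag{5.4}$$

For $C(\chi)\le d^{1/24}$, use the second bound, convexity, and $C(\pi\times\tilde\pi\otimes\chi)\ll C(\pi\times\tilde\pi)C(\chi)^4$. These characters have measure $\lesssim d^{1/12}$, so they contribute $\lesssim\kappa d^{-1/6}$.

Divide the other characters into $\lesssim1$ sets $\mathcal Y$ by fixing each of $C_v(\chi)$, $C_v(\chi^2)$ and $C_v(\mathrm{Ad}\,\pi\otimes\chi)$, exactly at finite places and dyadically at archimedean places. Let $B$ and $C'$ be the sizes of $C(\chi^2)$ and $C(\mathrm{Ad}\,\pi\otimes\chi)$ on $\mathcal Y$.

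We have $B^2\ll C'$. Indeed, at a finite place the adjoint parameter is orthogonal of dimension $3$. For a ramification group on which $\chi^2\ne1$, its $\chi^{-1}$-eigenspace is isotropic, and so has dimension at most $1$. At an archimedean place the parameters have the form $t,t\pm2\nu$, and two of them have modulus at least $|t|$.

The set $\mathcal Y$ is covered by $\lesssim1$ translates of a set $\{\chi:C_v(\chi)\le B_v\text{ for all }v\}$ with $\prod B_v\asymp B$. On such a translate one has the large sieve inequality

$$\int\Big|\sum_{N\mathfrak n\le Y}b_{\mathfrak n}\chi(\mathfrak n)\Big|^2d\chi\lesssim(B+Y)\sum|b_{\mathfrak n}|^2.$$

This follows from Plancherel's formula on the idele class group, since an adelic box of volume $Y/B$ contains $O(1+Y/B)$ points of $F$.

Apply the approximate functional equation to $L(1/2,\mathrm{Ad}\,\pi\otimes\chi)$. It has length $\lesssim C'^{1/2}$, and the part of the summation variable supported on $S$ can be summed absolutely. If $\pi$ is dihedral, there is also a polar term of size $\lesssim C'^{1/4}$, for a set of $\chi$ of measure $\lesssim1$. With (L1) we obtain

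$$\int_{\mathcal Y}|L(\tfrac12,\mathrm{Ad}\,\pi\otimes\chi)|^2d\chi\lesssim B+C'^{1/2}\ll C'^{1/2}.$$

Since $C(\pi\times\tilde\pi\otimes\chi)\asymp C(\chi)C'$, the first bound in (5.4) and (L3) show that $\mathcal Y$ contributes $\lesssim\kappa d^{-\delta_0/12}$. ∎

### 5.4. Sums over all ideals

Since $w\ge0$, the sum of $w(\mathfrak m)$ over $N\mathfrak m\le Y_1$ is $\ll\sum w(\mathfrak m)e^{-N\mathfrak m/Y_1}$. For cuspidal $\tau$, Mellin inversion and the convexity bound on $\Re s=1/2$ give

$$\sum\lambda_\tau(\mathfrak m)e^{-N\mathfrak m/Y_1}\lesssim(Y_1d)^{1/2}.$$

So for $1\le Y_1\le d^2$, (5.2) and Lemma 5.2 imply

$$\sum_{N\mathfrak m\le Y_1}w(\mathfrak m)\lesssim\kappa\big((Y_1d)^{1/2}+Y_1d^{-\delta_1}+Y_1^{3/2}/d\big).$$

Take $Y_1=Y^2/N\mathfrak c^2$, use the divisor bound, and sum over $N\mathfrak c\le Y$. With $\delta_2=\min(\delta_1,1/6)$, we find

$$\Sigma_1(Y)\lesssim\kappa Y^2d^{-\delta_2}\qquad(d^{2/3}\le Y\le d^{5/6}).\tag{5.5}$$

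This proves the assertion about $\Sigma_1$.

It also bounds the individual weights $\mu(\tau)$. Apply $\sum_{N\mathfrak a\le Y}\mathrm{sgn}(\lambda_\tau(\mathfrak a))T_{\mathfrak a}$ to $\rho$. As $w\ge0$, we get

$$\mu(\tau)\Big(\sum_{N\mathfrak a\le Y}|\lambda_\tau(\mathfrak a)|\Big)^2\le\Sigma_1(Y).$$

Put $r_\tau(Y)=Y^{-1}\sum_{N\mathfrak a\le Y}\lambda_\tau(\mathfrak a)^2$. Hölder's inequality and the fourth moment in (L1) give $r_\tau(Y)^3\lesssim(Y^{-1}\sum|\lambda_\tau(\mathfrak a)|)^2$. Since also $\mu(\tau)\lesssim\kappa$, it follows that

$$\mu(\tau)r_\tau(Y)\lesssim\kappa d^{-\delta_2/3}\qquad(d^{2/3}\le Y\le d^{5/6}).\tag{5.6}$$

### 5.5. Sums over squares

To use (5.6), we need a positive majorant that is compatible with the convolution (5.3).

**Lemma 5.3.** *There is $b=b(F)\in(0,1/4)$ with the following property. Put $V_1(x)=x^{-1}e^{-b|\log x|}$. There are functions $U,V$ on $(0,\infty)$ with*

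$$|U|\ll V_1,\qquad V\asymp V_1,\qquad V(x)=\sum_{\mathfrak k}U(xN\mathfrak k),$$

*where $\mathfrak k$ runs over all nonzero integral ideals. The Mellin transform $\tilde V$ is holomorphic for $|\Re s-1|<b$ and decays rapidly on vertical lines there.*

*Proof.* Choose a real $U_0\in C_c^\infty(0,\infty)$ with $\tilde U_0(1)=0$ and $\tilde U_0'(1)>0$. The function $V_0(x)=\sum_{\mathfrak k}U_0(xN\mathfrak k)$ has the entire Mellin transform $\zeta_F\tilde U_0$. So it decays rapidly at $0$ and $\infty$, and $\int V_0\,dx>0$.

Let $U$ and $V$ be the multiplicative convolutions of $U_0$ and $V_0$ with $V_1$. Then

$$\Big|\frac{V(x)}{V_1(x)}-\int V_0(t)\,dt\Big|\le\int|V_0(t)|\big(e^{b|\log t|}-1\big)dt.$$

Thus $V\asymp V_1$ if $b$ is small. The other assertions are immediate. ∎

Let $Z=d^{3/4}$, and put

$$\beta(\tau)=Z^{-1}\sum_{\mathfrak n}\lambda_\tau(\mathfrak n^2)V(N\mathfrak n/Z).$$

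By positivity, $\Sigma_2(Z)\ll\sum_{N\mathfrak n\le d^{5/6}}w(\mathfrak n^2)V(N\mathfrak n/Z)$. Insert (5.2), and complete the sum over $\mathfrak n$ in the cuspidal terms. This gives

$$\Sigma_2(Z)/Z\lesssim\sum_\tau\mu(\tau)|\beta(\tau)|+\kappa\big(d^{-\delta_2}+d^{-b/12}\big).\tag{5.7}$$

*Each term is small.* Write $\mathfrak k$ in Lemma 5.3 as the product of an ideal prime to $S$ and an ideal $\mathfrak s$ supported on $S$. By (5.3),

$$Z\beta(\tau)=\sum_{\mathfrak s}\sum_{\mathfrak a}\lambda_\tau(\mathfrak a)^2\,U(N\mathfrak a\,N\mathfrak s/Z).$$

Since $\sum_{\mathfrak s}N\mathfrak s^{-1+b}\lesssim1$, we obtain $|\beta(\tau)|\lesssim\sum_{Y=2^j\ge1}r_\tau(Y)e^{-b|\log(Y/Z)|}$. Use (5.6) in its range and (L1) outside it. With $\delta_3=\min(\delta_2/3,b/12)$, this gives

$$\mu(\tau)|\beta(\tau)|\lesssim\kappa d^{-\delta_3}\quad\text{for every }\tau.\tag{5.8}$$

*Few terms matter.* For $0<\alpha<b$,

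$$\beta(\tau)=\frac1{2\pi i}\int_{(1-\alpha)}\frac{L^S(s,\mathrm{Ad}\,\tau)}{\zeta_F^S(2s)}\tilde V(s)Z^{s-1}ds.$$

There are three possibilities for $\mathrm{Ad}\,\tau$:

- it is a cuspidal representation $\Pi$ of $\mathrm{GL}_3$;
- it is $\eta\boxplus\Pi$, with $\eta$ quadratic and $\Pi$ cuspidal on $\mathrm{GL}_2$;
- it is a sum of three quadratic characters.

Call $\tau$ *exceptional* in the third case, and also if $L(s,\Pi)$ has a zero with $\Re s\ge1-2\alpha$ and $|\Im s|\le Q^\varepsilon+10$. There are $\lesssim1$ quadratic characters unramified outside $S$, and $C(\Pi)\lesssim d^8$. By (L4) and (L5), the number of exceptional $\tau$ is therefore $\lesssim d^{O(\alpha)}$. Fix $\alpha$ so that this is $\lesssim d^{\delta_3/2}$. By (5.8), the exceptional terms contribute $\lesssim\kappa d^{-\delta_3/2}$ to (5.7).

For the other $\tau$, the Borel–Carathéodory and three circles theorems give $L(1-\alpha+it,\Pi)\lesssim1$ for $|t|\le Q^\varepsilon$. Larger $t$ contribute a negligible amount.

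In the second case, $\eta$ ramifies only where $\tau$ does. Since $d_v\ge q$ at finite places with $Q_v>1$, we have $C(\eta)\ll d$. Convexity then gives $L(1-\alpha+it,\eta)\lesssim d^{\alpha/2}$.

Hence $\beta(\tau)\lesssim Z^{-\alpha}d^{\alpha/2}=d^{-\alpha/4}$ for all non-exceptional $\tau$. By (5.1), these contribute $\lesssim\kappa d^{-\alpha/4}$ to (5.7). This completes the proof of Proposition 3.3. ∎

## 6. Bounds for local period integrals

We prove Proposition 3.1, and drop $v$ from the notation where possible. Suppose that $\pi_3=\mathrm{Ind}(\chi_1,\chi_2)$. Put

$$I(W_1,W_2,f)=\iint(W_1W_2)(a(y)n^-(x))\,f(n^-(x))\,\chi_1(y)|y|_v^{-1/2}\,d^\times y\,dx.$$

Given $\tilde f\in\mathrm{Ind}(\chi_1^{-1},\chi_2^{-1})$, let $f'\in\pi_3$ be the vector representing the natural pairing with $\tilde f$. Then

$$|\mathcal T(W_1,W_2,f)\,\mathcal T(W_1,W_2,f')|\asymp|I(W_1,W_2,f)\,I(\overline{W_1},\overline{W_2},\tilde f)|.\tag{6.1}$$

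See [MV, Lemma 3.4.2], and for non-tempered representations [CC, §5] and [HMN, §6.1].

### 6.1. Finite places

For trivial central characters, a lower bound of the required size is proved in [HMN, §§5–6] by computing with Gauss sums. We use similar vectors, but argue from the functional equation.

After twisting, $\pi_3=\mathrm{Ind}(|\cdot|^{s_0-1/2},|\cdot|^{1/2-s_0})$ with $|\Re s_0-1/2|\le\theta$, and the central characters satisfy $\omega_1\omega_2=1$. Let $c$ be the conductor exponent of $\pi_1\times\pi_2$, so that $Q_v=q^{2c}$. If $c=0$, a further twist makes $\pi_1$ and $\pi_2$ unramified, and there is nothing to prove. Assume $c>0$.

**Lemma 6.1.** *After twisting $\pi_1,\pi_2$ by inverse characters, there is an integer $\ell\ge1$ with $c(\omega_j)\le\ell$ and $c(\pi_j)+\deg L(s,\pi_j)\le2\ell$ for $j=1,2$. It satisfies $\ell\le c/2$ if $q$ is odd, and $\ell\le c/2+O(1)$ if $q$ is even.*

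*Proof.* For any Weil–Deligne representation, the conductor exponent plus the degree of the $L$-factor equals the Swan conductor plus the dimension. Let $t$ be the largest slope of the parameters of $\pi_1$ and $\pi_2$. Then $\ell=\lceil1+t\rceil$ has the first two properties.

For $q$ odd, twist so that the $\omega_j$ are tame. Each parameter then restricts to wild inertia as a sum of two inverse characters. So $2t\in\mathbb Z$, and for $0<u<t$ the $u$-th upper ramification group acts non-scalarly in one of the parameters. Its invariants in the tensor product have dimension at most $2$. The Swan conductor of the tensor product is therefore at least $2t$.

Since $c>0$, we have $\deg L(s,\pi_1\times\pi_2)\le2$. If $t\notin\mathbb Z$, one parameter is irreducible on inertia, and this degree is at most $1$. In either case $c\ge2\ell$.

For $q$ even, twist so that $c(\omega_j)=O(1)$. Apart from finitely many twist classes, a parameter is induced from a character $\vartheta$ of one of finitely many quadratic étale algebras. The product of $\vartheta$ with its conjugate has bounded conductor, so their quotient has conductor exponent $c(\vartheta)+O(1)$. The action is therefore non-scalar for $u<t-O(1)$, and $c\ge2t-O(1)$. ∎

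Take an unramified additive character, and give $\mathfrak o$ and $\mathfrak o^\times$ volume $1$. In either representation, let $W_m$ be the vector whose Kirillov function is the indicator of $|y|=q^m$.

**Lemma 6.2.** *For $m\ge\ell$, the vector $W_m$ is fixed by $K(m)$. For $m>\ell$ and $x\in\mathfrak o$, the Kirillov function of $n^-(x)W_m$ is supported on $|y|=q^m$.*

*Proof.* The vector $W_0$ is a combination of the translates of the newvector by $a(\varpi^{-i})$, with $0\le i\le\deg L(s,\pi_j)$. So it is fixed by $n^-(\mathfrak p^{2\ell})$, and $W_m=a(\varpi^m)W_0$ is fixed by $n^-(\mathfrak p^{2\ell-m})$. It is also fixed by $n(\mathfrak p^m)$ and by the diagonal subgroup of $K(\ell)$. This proves the first assertion.

If $m>\ell$, the lower triangular subgroup of $K(m-1)$ fixes $W_m$, and $K(m-1)/K(m)$ is abelian. Hence $n(t)n^-(x)W_m=n^-(x)n(t)W_m$ for $t\in\mathfrak p^{m-1}$. The average over $t$ vanishes, and this average is the projection onto $|y|\le q^{m-1}$. ∎

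Let $\Psi_m(s)$ be the integral $\Psi(s,1;\mathbf 1_{\mathfrak o^2})$ of Section 4 for the pair $(W_m,W_m)$. For $m\ge\ell$, Lemma 6.2 shows that $q^{-m(s-1)}\Psi_m(s)$ is a power series in $q^{-s}$. Call its constant term $u_m$.

A change of variables shows that $\mathbf 1_{\mathfrak o\times\mathfrak p}$ contributes $q^{-s}\Psi_{m-1}(s)$ to $\Psi_m(s)$. For $m>\ell$, the contribution of $\mathbf 1_{\mathfrak o\times\mathfrak o^\times}$ is a monomial, by Lemma 6.2. Therefore

$$\Psi_m(s)-q^{-s}\Psi_{m-1}(s)=u_mq^{m(s-1)}\qquad(m>\ell).\tag{6.2}$$

For large $m$, the vector $W_m$ is fixed by $n^-(\mathfrak o)$, so that $u_m=1-1/q$. Replacing $s$ by $1-s$ in (6.2) and using (4.1), we get

$$\Psi_m(s)-q^{s-1}\Psi_{m-1}(s)=z\,u_m\,q^{-ms}q^{c(s-1/2)}\frac{L(s)}{L(1-s)},\qquad|z|=1.$$

Expand in descending powers of $q^s$. For $j\ge1$, the coefficient of $q^{js}$ in $L(s)/L(1-s)$ is $O(q^{-j(1-2\theta)})$, and it vanishes if $j>4$. Comparing coefficients of $q^{ms}$ gives, for $m>\ell$ and $j=2m-c\ge1$,

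$$u_{m-1}=u_m\big(1+O(q^{-j(1/2-2\theta)})\big),\tag{6.3}$$

with $u_{m-1}=u_m$ if $j>4$.

*Suppose $q>q_0$.* Put $n=\lfloor c/2\rfloor\ge\ell$. By (6.3), $|u_n|\asymp1$. The Laurent polynomial $\Psi_n/L$ in $q^s$ has largest exponent $n$, and by (4.1) its exponents are symmetric about $c/2$. Hence $c=2n$ and

$$\Psi_n(s)=u_nq^{n(s-1)}L(s).$$

Apply (6.1) to the spherical vectors. Since $3\theta<1/2$, the local $L$-factors involved are $\asymp1$. Thus the spherical unit vector $\varphi_3$ satisfies $|\mathcal T(W_n,W_n,\varphi_3)|^2\asymp q^{-n}$.

*Suppose $q\le q_0$.* Choose $n=c/2+O(1)$ with $n>\ell$ and $2n\ge c+4$. Then $u_n=1-1/q$. Take $f(n^-(x))=\tilde f(n^-(x))=\mathbf 1_{\mathfrak o}(x)$. These vectors are fixed by $K(1)$, and by (6.2) the right side of (6.1) is $\asymp q^{-n}$. So one of $f,f'$, once normalized, is a vector $\varphi_3$ with $|\mathcal T(W_n,W_n,\varphi_3)|^2\gg q^{-n}$.

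In both cases, translate the pair $(W_n,W_n)$ by a uniformly random element of $J_v$, and put $d_v=D_v=q^n$. Properties (0), (1) and (3) are clear. Under the upper unipotent subgroup of $J_v$, the vector $W_n$ is a sum of $\asymp q^n$ eigenvectors with distinct characters and equal norms. This gives property (2).

### 6.2. Archimedean places: principal series

Let $\Omega_j=\nu_j^2-1/4$ be the Casimir eigenvalue of $\pi_j$. At a complex place there are two copies of $\mathfrak{sl}_2$, and the statements below apply to each. Put

$$R=(1+|\nu_1+\nu_2|)(1+|\nu_1-\nu_2|).$$

Then $Q_v^{1/4}\asymp R^e$, $\Omega_j\ll R^2$ and $\Omega_1-\Omega_2\ll R$. The random element $g$ will have a smooth density that is supported in a small fixed neighbourhood of $1$, and is invariant under conjugation by the maximal compact subgroup.

Suppose that $\pi_3=\mathrm{Ind}(\chi_1,\chi_2)$. Put $\eta=\eta_0R^{-\varepsilon}$, with $\eta_0$ a small constant, and put $Y=R/\eta^2$. Let $W$ be the unit multiple of a fixed bump function evaluated at $(y-Y)/(\eta Y)$. We view $W$ in the Kirillov models of both $\pi_1$ and $\overline{\pi_2}$.

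In these models, the standard basis of $\mathfrak{sl}_2$ acts by

$$\mathsf e=2\pi iy,\qquad\mathsf h=2y\partial_y-m_j,\qquad\mathsf f=\mathsf e^{-1}\big(\Omega_j-\mathsf h^2/4+\mathsf h/2\big).$$

Here $m_j\ll1$ comes from the central character. Any product of $r$ of the operators $\mathsf e-2\pi iY$, $\mathsf h$, $\mathsf f$ sends $W$ to a vector of norm $O_r((\eta Y)^r)$.

Conjugation by $n^-(x)$ preserves the span of these three operators. So the same bounds hold for the translates $W^1_x=\pi_1(n^-(x))W$ and $W^2_x=\overline{\pi_2}(n^-(x))W$, for $|x|\le1$. In particular, their norms on $|y-Y|\ge Y/4$ are $O_r(\eta^r)$.

Put $m(y)=\chi_1(y)|y|_v^{-1/2}$. Let $m^\flat$ be $m$ times a smooth cutoff to $|y-Y|\le Y/2$ that equals $1$ on $|y-Y|\le Y/4$. By (2.1), $\int|W_x^j|^2|y|_v^{-3/4}d^\times y\ll Y^{O(1)}$. Hölder's inequality, with $r$ large, then gives

$$\langle mW^1_x,W^2_x\rangle=\langle m^\flat W^1_x,W^2_x\rangle+O(\eta|m(Y)|).$$

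The first derivatives in $x$ of the inner product on the right are combinations of

$$\langle(m^\flat\mathsf f_1-\mathsf f_2m^\flat)W^1_x,W^2_x\rangle,$$

where the subscript on $\mathsf f$ indicates the representation. The second order terms of this operator cancel. So this quantity is

$$\ll\frac{|m(Y)|}Y\big(1+|\Omega_1-\Omega_2|+\|\mathsf hW_x^1\|\big)\ll\eta|m(Y)|.$$

Comparing with $x=0$, we find $\langle mW_x^1,W_x^2\rangle=m(Y)(1+O(\eta))$ for $|x|\le1$. The same argument applies with $\overline{\chi_1}^{\,-1}$ in place of $\chi_1$.

Let $f(n^-(x))=\tilde f(n^-(x))$ be a fixed nonnegative bump function supported on $|x|\le1/2$. The averages $\mathbb Eg^{-1}f$ and $\mathbb Eg^{-1}\tilde f$ are bounded, are supported on $|x|\le1$, and have integrals of modulus $\gg1$. Applying (6.1) to them gives

$$|\mathbb E\,\mathcal T(gW,g\overline W,f)|\;|\mathbb E\,\mathcal T(gW,g\overline W,f')|\gg Y^{-e}.$$

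Since $\pi_3$ is bounded and $\theta$-tempered, both $f$ and $f'$ have level $1$ and norm $\asymp1$. Take for $\varphi_3$ the normalization of the one giving the larger factor. Take the pair $(gW,g\overline W)$, and put $d_v=Y^e$ and $D_v=(\eta Y)^e$.

Properties (0), (1) and (3) hold. For property (2), integrate first along cosets of the upper unipotent subgroup, and use Plancherel's formula:

$$\int|\langle n(x)W,\xi\rangle|^2dx\ll\sup_y\frac{|W(y)|^2}{|y|_v}\,\|\xi\|^2\ll D_v^{-1}\|\xi\|^2.$$

### 6.3. Archimedean places: discrete series

It remains to treat a real place at which $\pi_3$ corresponds to a discrete series of bounded weight $k\ge2$.

Suppose first that $G_v=\mathrm{GL}_2(\mathbb R)$. Let $\varphi_3$ be the unit vector of weight $k$. Let $\xi_n\in\pi_1$ and $\xi_n'\in\pi_2$ be unit vectors of weight $n$, and put $c_n=\mathcal T(\xi_n,\xi'_{-n-k},\varphi_3)$. We set $c_n=0$ if one of these weights is absent.

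By Schur orthogonality, the Hermitian form $|\mathcal T(\cdot,\cdot,\varphi_3)|^2$ on $\pi_1\otimes\pi_2$ is an orthogonal projection times a constant $\asymp1$. It is nonzero and has rank one, so $\sum|c_n|^2\asymp1$.

The lowering operator kills $\varphi_3$. Invariance of $\mathcal T$ therefore gives

$$|c_n|^2=|c_{n-2}|^2\frac{(n-1)^2-4\nu_1^2}{(n+k-1)^2-4\nu_2^2}=|c_{n-2}|^2\Big(1-\frac{2k}n+O\Big(\frac R{n^2}\Big)\Big)$$

for $|n|\ge n_0$, where $n_0$ is a large constant multiple of $R$. So on each of the two rays $|n|\ge n_0$, the sequence $|c_n|^2$ is comparable to a multiple of $|n|^{-k}$. Since $k\ge2$, it follows that

$$\sum_{|n|\le2n_0}|c_n|^2\gg1.$$

By the pigeonhole principle, for some $D_v\ll R$ there are $D_v$ indices $|n|\le2n_0$ with $|c_n|^2\gg1/(D_v\log2R)$. Adjust the phases so that these $c_n$ are positive. Choose $n$ uniformly among them, and take the pair $(g\xi_n,g\xi'_{-n-k})$, with $d_v\asymp R$.

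Our choice of density makes $\mathbb Eg^{-1}\varphi_3$ a multiple of $\varphi_3$, with coefficient of modulus at least $1/2$. This gives property (1). Property (2) is Bessel's inequality, and (0) and (3) are clear.

Finally, suppose that $G_v$ is compact modulo its centre. Then $\pi_1$ and $\pi_2$ have dimension $O(R)$, all their unit vectors have level $R$, and $\dim\pi_3\ll1$. The form $\mathcal T$ has Hilbert–Schmidt norm $\asymp1$. Hence so does $\mathcal T(\cdot,\cdot,\varphi_3)$ for some unit vector $\varphi_3$. The preceding argument applies, with the singular values of this bilinear form in place of the $c_n$. This completes the proof of Proposition 3.1. ∎
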